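# Refined positivity of the equivariant Chern–Schwartz–MacPherson coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aluffi and Mihalcea conjectured that the equivariant Chern–Schwartz–MacPherson class of a Schubert cell has Graham positive Schubert coefficients, and that the nonequivariant coefficients are strictly positive on the whole Bruhat interval. We prove both conjectures for all flag varieties, including Kac–Moody ones. In finite type, each coefficient is a sum of products of distinct factors $1+\beta$, where $\beta$ is a positive root. The proof identifies the class of a cell with the class of one irreducible cone of vector fields, and then slices this cone by invariant hyperplanes. We also show that a combinatorial rule for the classes of Hessenberg varieties, which are top-degree parts of certain of these coefficients, would be equivalent to a rule for all type A Schubert structure constants.

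## 1. Introduction

We prove the positivity conjectures of Aluffi and Mihalcea [AM] for the Chern–Schwartz–MacPherson (CSM) classes of Schubert cells. Our result also bounds how often a root can occur in a term. It is thus parallel to Anderson's refined positivity [And] for the double Edelman–Greene coefficients of Lam, Lee and Shimozono [LLS], which Chou and Yu [CY] recently explained combinatorially.

### From double Schubert polynomials to CSM coefficients

Like the double Edelman–Greene coefficients, our coefficients arise from the specialization $\mathbf x\mapsto\mathbf y$. Let $s_i$ exchange $x_i$ and $x_{i+1}$, and put
$$\partial_i=\frac{1-s_i}{x_i-x_{i+1}},\qquad \mathcal T_i=s_i+\hbar\,\partial_i .$$
For $v,w\in S_n$ and a reduced expression $w=s_{i_1}\cdots s_{i_k}$, apply these operators to the double Schubert polynomial of $v$:
$$m^w_v(\hbar):=\big(\mathcal T_{i_1}\cdots\mathcal T_{i_k}\mathfrak S_v(\mathbf x;\mathbf y)\big)\big|_{\mathbf x\mapsto\mathbf y}.\tag{1}$$
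At $\hbar=0$ this is the localization of a Schubert class, given by Billey's formula [Bil]. At $\hbar=1$ it is a coefficient of an equivariant CSM class [AM]. Here the positive roots are $y_j-y_i$ with $i<j$.

We take the geometric description as the definition in general. Let $G$ be a complex semisimple or Kac–Moody group, with maximal torus, Borel subgroup and parabolic subgroup $T\subset B\subset P$. For a minimal coset representative $w$, let $X_w^\circ=BwP/P$, and let $X_w$ be its closure. The **CSM coefficients** are defined by
$$c^T_{SM}(X_w^\circ)=\sum_{v\le w}m^w_v\,[X_v].$$
The polynomial $m^w_v$ has degree at most $\ell(v)$. We write $m^w_v(\hbar)$ for its homogenization in degree $\ell(v)$.

### Positivity of CSM coefficients

**Conjecture 1.1** ([AM], in finite type). *For $v\le w$, the polynomial $m^w_v$ has nonnegative coefficients in the simple roots, and its constant term is strictly positive.*

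The constant term is the nonequivariant coefficient. Huh [Huh] settled the nonequivariant problem for Grassmannians. Aluffi, Mihalcea, Schürmann and Su [AMSS] proved that the constant term is nonnegative in every finite type, using characteristic cycles of Verma modules. We know of no earlier proof of the full conjecture. Our main result is the following stronger statement.

**Theorem 1.2.** *For $v\le w$, the polynomial $m^w_v(\hbar)$ is a nonempty sum of products of $\ell(v)$ factors $\hbar+\beta$, where $\beta$ is a positive root. In each product, a root $\beta$ occurs at most $\dim\mathfrak g_\beta$ times. In particular, the factors are distinct in finite type, and Conjecture 1.1 holds for every Kac–Moody flag variety.*

One cannot obtain this by replacing each root $\beta$ in Billey's formula by $\hbar+\beta$. For $w=s_2s_1$ and $v=s_1$, Billey's formula gives the single root $y_3-y_1$, whereas (1) gives
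$$m^w_v(\hbar)=2\hbar+y_3-y_1=(\hbar+y_2-y_1)+(\hbar+y_3-y_2).\tag{2}$$

### Cones of vector fields

The proof uses little about flag varieties beyond the finiteness of the Bruhat decomposition. We therefore work in the following setting.

**Setting 1.3.** Let $B=T\ltimes U$, where $T$ is a nontrivial complex torus and $U$ is unipotent. Assume that the weights $\beta_1,\dots,\beta_N$ of $T$ on $\mathfrak n=\operatorname{Lie}U$, listed with multiplicity, are nonzero. Let $X$ be a closed $B$-stable subvariety of the projectivization of a finite-dimensional $B$-module. Assume that $U$ has finitely many orbits in $X$.

**Theorem 1.4.** *In Setting 1.3, for every $U$-orbit $O$ there are integers $a_{O',I}\ge0$ such that*
$$c^T_{SM}(O)=\sum_{O'}\ \sum_{\substack{I\subseteq[N]\\ |I|=\dim O'}}a_{O',I}\prod_{i\in I}(1+\beta_i)\;[\overline{O'}],$$
*where $O'$ runs over the $U$-orbits in $\overline O$.*

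Take a general $\lambda\in\operatorname{Lie}T$ and put $\mathfrak a=\mathbb C\lambda\oplus\mathfrak n$. Each $\xi\in\mathfrak a\setminus\mathfrak n$ defines a vector field on $O$ with exactly one zero $x$. Let $Y_O\subset X\times\mathfrak a$ be the closure of the set of these pairs $(x,\xi)$. The key step, Proposition 4.3, says that the homogenized CSM class of $O$ is the equivariant class of $Y_O$.

Logarithmic vector fields were used for this problem by Huh [Huh], who worked with resolutions having finitely many orbits. Our argument allows any equivariant resolution, since the excess locus is contracted in $X\times\mathfrak a$. Cones over the flag variety appear in [AMSS] as characteristic cycles. Deforming nilpotent elements to regular semisimple ones is a standard device of Springer theory [CG].

### Slicing cones

In §3 we cut $Y_O$ by a flag of $B$-stable subspaces of $\mathfrak a$. At each step, either the variety breaks into $B$-stable divisors, or we collect one factor $\hbar+\beta_i$. The process ends at orbit closures. This is the familiar recursion for multidegrees, which goes back to Joseph [Jos]. Knutson [Knu] observed the analogous distinctness of roots in Graham's positivity theorem.

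### Comparison with Schubert structure constants

Our formula is a sum over chains of subvarieties, so it is geometric. We do not obtain a combinatorial rule like that of [CY]. Nor do we solve the central problem of finding a rule for the Schubert structure constants $c_{u,v}^w$; see [Yu] and [HY] for recent progress. The following result shows how close that problem is to the polynomials (1).

Let $w_0\in S_n$ be the longest element, and let $v$ be dominant. After $y_i\mapsto x_{n+1-i}$, the polynomial $m^{w_0}_v(0)$ becomes $\prod_{j>h(i)}(x_i-x_j)$ for a Hessenberg function $h$. Anderson and Tymoczko [AT] showed that this product represents the regular Hessenberg variety of $h$, and raised the problem of its Schubert expansion. A rule is known for the permutahedral variety [NT]; see [KSS] for related degenerations.

**Theorem 1.5.** *Every structure constant of $H^*(Fl_n)$ is a Schubert coefficient of the Hessenberg class*
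$$H_n:=\prod_{1\le i,\ i+n<j\le 3n}(x_i-x_j)\in H^*(Fl_{3n}).$$
*The Schubert coefficients of Hessenberg classes lie in $\#\mathrm P$ if and only if the type A Schubert structure constants do.*

We prove this in §5, independently of the other sections.

## 2. Background

We use Setting 1.3 in §§2–4. An *orbit* means a $U$-orbit in $X$.

### Orbits

**Lemma 2.1.** *Each orbit $O$ is $B$-stable and contains exactly one $T$-fixed point $x_O$. The weights of $T$ on the tangent space to $O$ at $x_O$ are nonzero. Every irreducible closed $B$-stable subset of $X$ is an orbit closure.*

*Proof.* The torus permutes the finitely many orbits. It is a divisible group, so it preserves each of them. Hence the stabilizer in $B$ of a point of $O$ surjects onto $B/U$, and contains a maximal torus of $B$. All maximal tori of $B$ are conjugate under $U$. So some $x_O\in O$ is fixed by $T$, and its stabilizer is $T\ltimes U_{x_O}$.

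Suppose that $ux_O$ is also fixed by $T$, with $u\in U$. Then $u^{-1}Tu$ is a maximal torus of this stabilizer, so it equals $hTh^{-1}$ for some $h\in U_{x_O}$. Thus $uh$ normalizes $T$. Its commutators with $T$ lie in $T\cap U=1$, so $\log(uh)\in\mathfrak n^T=0$. Therefore $ux_O=x_O$.

The tangent space at $x_O$ is a quotient of the $T$-module $\mathfrak n$. The last assertion follows from the finiteness of the set of orbits. ∎

### Equivariant Chow groups

We use the equivariant Chow groups of [EG], and identify a character with the first Chern class of the corresponding representation. Put $\mathbb T=T\times\mathbb C^*$, and let $\hbar$ be the standard character of the second factor. This factor acts trivially on $X$, so $A^{\mathbb T}_*(X)=A^T_*(X)[\hbar]$.

We need three standard facts. They follow from [Ful, §§1.8, 3.3, 14.1] by passing to the approximation spaces of [EG].

1. For a $\mathbb T$-module $V$, flat pullback $A^{\mathbb T}_k(X)\to A^{\mathbb T}_{k+\dim V}(X\times V)$ is an isomorphism.
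2. We have $A_k^{\mathbb T}(M)=0$ for $k>\dim M$. For a closed invariant subset $M'\subset M$, the sequence $A^{\mathbb T}_k(M')\to A^{\mathbb T}_k(M)\to A^{\mathbb T}_k(M\setminus M')\to0$ is exact.
3. Let $s$ be an invariant section of a rank $d$ equivariant bundle $E$ on a smooth variety $M$, with zero scheme $\mathcal Z$. There is a *localized top Chern class* in $A^{\mathbb T}_{\dim M-d}(\mathcal Z)$ whose image in $M$ is $c_d^{\mathbb T}(E)\cap[M]$. On an invariant open set where $\mathcal Z$ has codimension $d$, it restricts to the fundamental class of $\mathcal Z$.

### CSM classes

Ohmoto [Ohm] constructed an additive map $c^T_{SM}$ from invariant constructible functions to equivariant Chow groups. It commutes with proper equivariant pushforward. On a smooth variety $Z$, it sends the constant function $1$ to $c^T(T_Z)\cap[Z]$. The CSM class of a subset is the image of its indicator function.

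Fix an orbit $O$ of dimension $d$. By equivariant resolution of singularities [Kol, Ch. 3], there are a smooth projective $B$-variety $Z$ and an equivariant map $\pi:Z\to\overline O$ with two properties. The map is an isomorphism over $O$, and $D=Z\setminus O$ is a simple normal crossings divisor. The components $D_i$ of $D$ are $B$-stable, since $B$ is connected. Let
$$E:=T_Z(-\log D)$$
be the bundle of vector fields tangent to $D$, and define
$$C_O(\hbar):=\sum_{i=0}^d\hbar^{d-i}\,\pi_*\big(c_i^T(E)\cap[Z]\big)\in A_0^{\mathbb T}(X).\tag{3}$$
The next lemma is the equivariant form of a formula of Aluffi [Alu].

**Lemma 2.2.** *We have $C_O(1)=c^T_{SM}(O)$.*

*Proof.* Apply inclusion–exclusion to the smooth intersections of the $D_i$. By adjunction, the CSM class of $O$ in $Z$ is
$$c^T(T_Z)\prod_i\Big(1-\frac{[D_i]}{1+[D_i]}\Big)=\frac{c^T(T_Z)}{\prod_i(1+[D_i])}.$$
The exact sequence $0\to E\to T_Z\to\bigoplus_i\mathcal O_{D_i}(D_i)\to0$ shows that this equals $c^T(E)$. Now push forward along $\pi$. ∎

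For a Schubert cell, it follows that $C_{X_w^\circ}(\hbar)=\sum_v m^w_v(\hbar)[X_v]$.

## 3. Slicing cones

Fix $\lambda\in\operatorname{Lie}T$ such that $\chi(\lambda)\neq0$ for every nonzero character $\chi$ of $T$. Only countably many hyperplanes are excluded, so such an element exists. Set
$$\mathfrak a:=\mathbb C\lambda\oplus\mathfrak n\subseteq\operatorname{Lie}B,$$
and let $t:\mathfrak a\to\mathbb C$ be the coefficient of $\lambda$. The adjoint action of $B$ preserves $\mathfrak a$ and $t$. We let $\mathbb C^*$ scale $\mathfrak a$ with weight $\hbar$.

By the Lie–Kolchin theorem, there is a complete flag of $B$-submodules
$$\mathfrak a=\mathfrak a_0\supset\mathfrak a_1=\mathfrak n\supset\mathfrak a_2\supset\cdots\supset\mathfrak a_{N+1}=0.$$
Number the weights so that $T$ acts on $\mathfrak a_i/\mathfrak a_{i+1}$ by $\beta_i$, where $\beta_0:=0$.

**Definition 3.1.** A **cone** is an irreducible closed subvariety of $X\times\mathfrak a$ stable under $B\times\mathbb C^*$. A **slicing chain** of a cone $Y$ is a sequence
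$$Y=Y_0\supseteq Y_1\supseteq\cdots\supseteq Y_{N+1},$$
where $Y_{i+1}$ is an irreducible component of $Y_i\cap(X\times\mathfrak a_{i+1})$.

Step $i$ **stalls** if $Y_{i+1}=Y_i$, and its weight is then $\hbar+\beta_i$. Otherwise $Y_i\cap(X\times\mathfrak a_{i+1})$ is a Cartier divisor on $Y_i$, and the weight of step $i$ is the multiplicity of $Y_{i+1}$ in this divisor. Let $\operatorname{wt}(Y_\bullet)$ be the product of the weights of the $N+1$ steps.

Each $Y_i$ is a cone, because $B\times\mathbb C^*$ is connected. By Lemma 2.1, the last term $Y_{N+1}\subseteq X$ is an orbit closure.

For a cone $Y\subseteq X\times\mathfrak a_i$, let $\langle Y\rangle_i\in A_*^{\mathbb T}(X)$ be the class whose pullback to $X\times\mathfrak a_i$ is $[Y]$.

**Proposition 3.2.** *For every cone $Y$,*
$$\langle Y\rangle_0=\sum_{Y_\bullet}\operatorname{wt}(Y_\bullet)\,[Y_{N+1}],$$
*where the sum is over the slicing chains of $Y$.*

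*Proof.* Let $Y'\subseteq X\times\mathfrak a_i$ be a cone. The Gysin pullback of $[Y']$ to the divisor $X\times\mathfrak a_{i+1}$ is the flat pullback of $\langle Y'\rangle_i$. The normal bundle of this divisor is trivial with weight $\hbar+\beta_i$.

If $Y'$ lies in the divisor, the self-intersection formula gives
$$\langle Y'\rangle_i=(\hbar+\beta_i)\langle Y'\rangle_{i+1}.$$
Otherwise the Gysin pullback is the cycle $\sum_j e_j[Y''_j]$ of the intersection, and
$$\langle Y'\rangle_i=\sum_j e_j\langle Y''_j\rangle_{i+1}.$$
Apply these two rules for $i=0,\dots,N$. ∎

It remains to find a cone whose class is $C_O(\hbar)$.

## 4. The cone of an orbit and logarithmic vector fields

### Preparation

**Lemma 4.1.** *The map $(u,c)\mapsto c\operatorname{Ad}(u)\lambda$ is an isomorphism from $U\times\mathbb C^*$ to $\{t\neq0\}\subset\mathfrak a$.*

*Proof.* The operator $\operatorname{ad}\lambda$ is invertible on $\mathfrak n$. So the stabilizer of $\lambda$ in $U$ is finite, and hence trivial. The orbit $\operatorname{Ad}(U)\lambda$ therefore has dimension $N$ and lies in $\lambda+\mathfrak n$. Orbits of unipotent groups on affine varieties are closed, so it is all of $\lambda+\mathfrak n$. The lemma follows by scaling. ∎

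**Definition 4.2.** For an orbit $O$, let
$$\Gamma_O:=\{(ux_O,\ c\operatorname{Ad}(u)\lambda):u\in U,\ c\in\mathbb C^*\},$$
and let $Y_O$ be its closure in $X\times\mathfrak a$.

The torus $T$ fixes $(x_O,\lambda)$, so $\Gamma_O$ is a $B\times\mathbb C^*$-orbit. By Lemma 4.1, it projects isomorphically onto $\{t\neq0\}$. Thus $Y_O$ is a cone of dimension $N+1$.

### Example of the argument

Let $B\subset GL_3$ be the upper triangular group, let $X=\mathbb P^2$ have coordinates $[p_1:p_2:p_3]$, and let $O=\{p_3\neq0\}$. Then $\Gamma_O$ pairs a matrix $\xi$ with the eigenline of its last diagonal entry. Putting $\mu_i=\lambda_i-\lambda_3$, the cone $Y_O$ has equations
$$t\mu_1p_1+\xi_{12}p_2+\xi_{13}p_3=0,\qquad t\mu_2p_2+\xi_{23}p_3=0.$$
We slice by $t,\xi_{12},\xi_{23},\xi_{13}$ in this order. Write $b_{ij}=\hbar+y_j-y_i$. The divisor $t=0$ has three components, each of multiplicity one.

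- The component $\{p_2=p_3=0\}$ never stalls. It contributes $[\mathrm{pt}]$.
- The component $\{p_3=\xi_{12}=0\}$ stalls at $\xi_{12}$. It contributes $b_{12}[\mathbb P^1]$.
- The component $\{\xi_{23}=\xi_{12}p_2+\xi_{13}p_3=0\}$ splits at $\xi_{12}=0$ into the pieces $p_3=0$ and $\xi_{13}=0$. These contribute $b_{23}[\mathbb P^1]$ and $b_{23}b_{13}[\mathbb P^2]$.

Hence
$$\langle Y_O\rangle_0=b_{13}b_{23}[\mathbb P^2]+(b_{12}+b_{23})[\mathbb P^1]+[\mathrm{pt}].$$
The middle coefficient is exactly the decomposition (2).

### Main arguments

**Proposition 4.3.** *For every orbit $O$, we have $C_O(\hbar)=\langle Y_O\rangle_0$. Moreover, $C_O(0)=[x_O]$.*

We defer the proof to the next subsection and first derive the main theorems.

**Corollary 4.4.** *We have*
$$C_O(\hbar)=\sum_{Y_\bullet}\operatorname{wt}(Y_\bullet)\,[Y_{N+1}],$$
*summed over the slicing chains of $Y_O$. Each weight is a positive integer times $\prod_{i\in I}(\hbar+\beta_i)$, for a subset $I\subseteq[N]$ of size $\dim Y_{N+1}$.*

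*Proof.* The formula combines Propositions 3.2 and 4.3. Let $I$ be the set of steps at which a chain stalls. We have $0\notin I$, because $t$ does not vanish identically on $Y_O$. Every step outside $I$ lowers the dimension by one. There are $N+1$ steps and $\dim Y_O=N+1$, so $\dim Y_{N+1}=|I|$. ∎

*Proof of Theorem 1.4.* Put $\hbar=1$ in Corollary 4.4 and use Lemma 2.2. ∎

*Proof of Theorem 1.2.* The Schubert variety $X_w$ embeds in the projectivization of a Demazure module, which is a finite-dimensional representation of the Borel subgroup [Kum, Chs. VII–VIII]. Let $U$ be the image of the (pro-)unipotent radical in this representation. Its Lie algebra is a quotient of $\bigoplus_{\beta>0}\mathfrak g_\beta$. Its weights are therefore positive roots, and $\beta$ occurs at most $\dim\mathfrak g_\beta$ times. The $U$-orbits in $X_w$ are the cells $X_v^\circ$ with $v\le w$.

Thus Setting 1.3 applies to $T\ltimes U$ and $X_w$. Corollary 4.4 writes $m^w_v(\hbar)$ as a sum of products of the required form.

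We still need this sum to be nonempty. By Proposition 4.3, $m^w_v(0)$ is the coefficient of $[X_v]$ in the class of the point $wP$. This coefficient is the localization at $wP$ of the Schubert class $\sigma_v$ dual to $[X_v]$. By Billey's formula ([Bil]; see [Kum, Ch. XI] for Kac–Moody groups), it is a sum of products of positive roots. The terms are indexed by the reduced subwords for $v$ of a reduced word for $w$. For $v\le w$ such a subword exists, so $m^w_v(0)\neq0$.

Finally, at $\hbar=1$ each product has nonnegative coefficients in the simple roots and has constant term $1$. This gives Conjecture 1.1. ∎

In finite type, the cone also gives the nonequivariant coefficient a direct meaning. Take $X=G/P$, let $U$ be the unipotent radical of $B$, and let $X^v=\overline{B^-vP/P}$.

**Corollary 4.5.** *For $v\le w$, the constant term of $m^w_v$ is the degree of the affine variety*
$$K^w_v:=\{\operatorname{Ad}(u)\lambda: u\in U,\ uwP\in X^v\}\subseteq\lambda+\mathfrak n.$$

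*Proof.* Let $Y=Y_{X_w^\circ}$, with projection $p:Y\to X$. Apply Kleiman's theorem [Kle] to $Y\cap\{t\ne0\}$ and to $Y\cap\{t=0\}$. For general $g\in G$, the preimage $p^{-1}(gX^v)$ has codimension $\ell(v)$, is a generically transverse preimage, and has no component in $\{t=0\}$. A general $g$ lies in $BB^-$, and $p$ is $B$-equivariant. So the same holds for $g=1$, and
$$\sigma_v\cap[Y]=[p^{-1}(X^v)].$$
Push this identity forward to $\mathfrak a$. By Proposition 4.3, the left side becomes $m^w_v(\hbar)[\mathfrak a]$. By Lemma 4.1, the right side becomes the class of the closure of $\mathbb C^*K^w_v$. After forgetting the action of $T$, that class is $\deg(K^w_v)\,\hbar^{\ell(v)}[\mathfrak a]$. ∎

### Proofs

We now prove Proposition 4.3. Keep $\pi:Z\to\overline O$, $D$ and $E$ as in §2, and regard $\Gamma_O$ also as a subset of $Z\times\mathfrak a$.

Since $B$ preserves $D$, each $\xi\in\mathfrak a$ defines a section of $E$. Let $s(z,\xi)\in E_z$ be its value at $z$. This is $B$-equivariant and linear in $\xi$. Hence $s$ is a $B\times\mathbb C^*$-invariant section of $E\otimes\mathbb C_\hbar$ on $Z\times\mathfrak a$. Let $\mathcal Z$ be its zero scheme. We study $\mathcal Z$ separately over $t\neq0$ and over $t=0$.

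**Lemma 4.6.** *The zero scheme of the section of $E$ defined by $\lambda$ is the reduced point $x_O$. Consequently $\mathcal Z\cap\{t\neq0\}=\Gamma_O$ as schemes.*

*Proof.* Every proper closed subgroup of $T$ lies in the kernel of a nonzero character. By the choice of $\lambda$, the ordinary vector field of $\lambda$ therefore vanishes exactly at the $T$-fixed points.

Over $O$, the bundle $E$ is the tangent bundle. By Lemma 2.1, the only zero there is $x_O$. The linearization of the vector field at $x_O$ has nonzero eigenvalues, so this zero is reduced.

Suppose that the section also vanishes at $z\in D$. Then $z$ is $T$-fixed. Let $D_1,\dots,D_r$ be the components of $D$ through $z$, so $r\ge1$. Choose a $T$-stable affine neighborhood of $z$. The ideals of $z$ and of the $D_i$ are spanned by eigenfunctions of $T$. So we can choose eigenfunctions $z_1,\dots,z_d$ that form local coordinates at $z$, with $z_i$ a local equation of $D_i$ for $i\le r$. For suitable characters $\chi_i$, the vector field is
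$$\sum_{i=1}^d\chi_i(\lambda)\,z_i\frac{\partial}{\partial z_i}.$$
A local frame of $E$ consists of $z_i\,\partial/\partial z_i$ for $i\le r$ and $\partial/\partial z_i$ for $i>r$. Vanishing in the fiber $E_z$ thus means that $\chi_i(\lambda)=0$ for all $i\le r$.

The vector field then vanishes along $z_{r+1}=\dots=z_d=0$ near $z$. This locus meets $O$ in a set of dimension $r\ge1$, contradicting the uniqueness of $x_O$.

The second assertion follows from the first by Lemma 4.1 and the invariance of $s$. ∎

Over $t=0$, the scheme $\mathcal Z$ may have components of dimension greater than $N+1$. The next lemma shows that its image is nevertheless small.

**Lemma 4.7.** *The image $\Sigma$ of $\mathcal Z\cap\{t=0\}$ in $X\times\mathfrak a$ is closed and has dimension at most $N$.*

*Proof.* It is closed because $\pi\times\mathrm{id}$ is proper. Let $(z,\xi)\in\mathcal Z$ with $\xi\in\mathfrak n$. The one-parameter group generated by $\xi$ fixes $z$, and so it fixes $\pi(z)$. Therefore
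$$\Sigma\subseteq\{(x,\xi)\in X\times\mathfrak n:\xi\in\operatorname{Lie}U_x\}.$$
Over an orbit $O'$, the set on the right has fibers of dimension $N-\dim O'$, and hence has dimension $N$. There are finitely many orbits. ∎

*Proof of Proposition 4.3.* The variety $Z\times\mathfrak a$ has dimension $d+N+1$, and $E$ has rank $d$. Let $\zeta\in A^{\mathbb T}_{N+1}(\mathcal Z)$ be the localized top Chern class of $s$. Its image in $Z\times\mathfrak a$ is
$$c_d^{\mathbb T}(E\otimes\mathbb C_\hbar)\cap[Z\times\mathfrak a]=\sum_{i=0}^d\hbar^{d-i}c_i^T(E)\cap[Z\times\mathfrak a].$$
By (3), its pushforward to $X\times\mathfrak a$ is the flat pullback of $C_O(\hbar)$.

We compute this pushforward a second time. Let $\widetilde Y$ be the closure of $\Gamma_O$ in $Z\times\mathfrak a$. By Lemma 4.6, the classes $\zeta$ and $[\widetilde Y]$ have the same restriction to $\mathcal Z\cap\{t\neq0\}$. So $\zeta-[\widetilde Y]$ comes from $A_{N+1}^{\mathbb T}(\mathcal Z\cap\{t=0\})$. The pushforward of this difference factors through $A^{\mathbb T}_{N+1}(\Sigma)$, which is zero by Lemma 4.7.

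The map $\widetilde Y\to Y_O$ is birational. Hence $\zeta$ pushes forward to $[Y_O]$, and $C_O(\hbar)=\langle Y_O\rangle_0$.

For the last assertion, $\lambda$ defines a $T$-invariant section of $E$. By Lemma 4.6, its zero scheme is the reduced point $x_O$. So $c_d^T(E)\cap[Z]=[x_O]$, and (3) gives $C_O(0)=[x_O]$. ∎

## 5. Hessenberg classes and structure constants

In this section cohomology is nonequivariant. On the variety of flags $V_\bullet$, put $x_i=c_1((V_i/V_{i-1})^*)$, so that $\sigma_u=\mathfrak S_u(\mathbf x)$. On a product of two flag varieties, we write $a_i$ and $b_j$ for these classes on the two factors.

**Lemma 5.1.** *Fix $\mathbb C^n\subseteq\mathbb C^k$. The locus of pairs $(A_\bullet,B_\bullet)\in Fl_n\times Fl_k$ with $A_i=B_i$ for all $i\le n$ has class*
$$\prod_{i=1}^n\ \prod_{j=i+1}^k(a_i-b_j).$$

*Proof.* Impose the conditions in order. Once the first $i-1$ hold, the next is the vanishing of the map $A_i/A_{i-1}\to\mathbb C^k/B_i$. For fixed $A_\bullet$, this cuts out one reduced point in the projective space of choices of $B_i$. The section is therefore transverse to the zero section, and its Euler class is $\prod_{j>i}(a_i-b_j)$. ∎

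**Proposition 5.2.** *For $u_1,u_2,u_3\in S_n$, define $z\in S_{3n}$ by*
$$z(i)=2n+u_1(i),\qquad z(n+i)=u_2(i),\qquad z(2n+i)=n+u_3(i)\qquad(i\in[n]).$$
*Then*
$$\int_{Fl_{3n}}\sigma_z\,H_n=\int_{Fl_n}\sigma_{u_1}\sigma_{u_2}\sigma_{u_3}.$$

*Proof.* Let $u\in S_n$ and $u'\in S_{2n}$. The permutation $[2n+u(1),\dots,2n+u(n),u'(1),\dots,u'(2n)]$ has Schubert polynomial
$$(x_1\cdots x_n)^{2n}\,\mathfrak S_u(x_1,\dots,x_n)\,\mathfrak S_{u'}(x_{n+1},\dots,x_{3n}).$$
Indeed, this is clear when $u$ and $u'$ are longest elements, and the general case follows by applying $\partial_i$ with $i\neq n$. We use it with $u=u_1$ and $u'=u_2\times u_3$.

The monomial $(x_1\cdots x_n)^{2n}$ is the class of a fiber $Fl_n\times Fl_{2n}$ of the map $V_\bullet\mapsto V_n$. On this fiber, $x_i=a_i$ and $x_{n+j}=b_j$. The left side of the proposition thus equals
$$\int_{Fl_n\times Fl_{2n}}\sigma_{u_1}(a)\,\sigma_{u_2\times u_3}(b)\prod_{i=1}^n\prod_{j=i+1}^{2n}(a_i-b_j)\prod_{1\le i<j\le n}(b_i-b_{n+j}).$$
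By Lemma 5.1, the first product restricts the integral to the locus where $A_i=B_i$ for $i\le n$. This locus is $Fl_n\times Fl(\mathbb C^{2n}/\mathbb C^n)$. There $b_i=a_i$ for $i\le n$, and we put $a'_i=b_{n+i}$.

The class $\sigma_{u_2\times u_3}$ restricts to $\sigma_{u_2}(a)\sigma_{u_3}(a')$. To see this, note that the products of Schubert varieties in this locus are the Schubert varieties of $Fl_{2n}$ indexed by $S_n\times S_n$. The integral becomes
$$\int_{Fl_n\times Fl_n}\sigma_{u_1}(a)\,\sigma_{u_2}(a)\,\sigma_{u_3}(a')\prod_{i<j}(a_i-a'_j).$$
By Lemma 5.1 with $k=n$, the remaining product is the class of the diagonal. ∎

*Proof of Theorem 1.5.* Take $(u_1,u_2,u_3)=(u,v,w_0w)$ in Proposition 5.2. The right side is $c_{u,v}^w$. The left side is the coefficient in $H_n$ of the Schubert class dual to $\sigma_z$. The permutation $z$ is computable in polynomial time. This proves the first assertion and one direction of the second.

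The other direction is contained in [AT]. A Hessenberg class in $Fl_k$ equals $\mathfrak S_v(x_1,\dots,x_k;x_k,\dots,x_1)$ for an explicit dominant $v$. By the Cauchy formula, this is $\sum\sigma_p\,\sigma_{w_0qw_0}$, summed over the factorizations $v=q^{-1}p$ with $\ell(v)=\ell(p)+\ell(q)$. Each of its Schubert coefficients is therefore a sum of structure constants over a set of pairs recognizable in polynomial time. The class $\#\mathrm P$ is closed under such sums. ∎
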